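\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{again}{Theorem}
\newenvironment{restated}[1]{\renewcommand\theagain{\ref*{#1}}\again}{\endagain}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\Hb}{H_{\mathrm{b}}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Bounded cohomology of groups acting on buildings]{Bounded cohomology of groups acting Weyl-transitively on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the continuous bounded cohomology of a complete Kac--Moody group over a finite field is isomorphic, in every degree, to the bounded cohomology of its Weyl group. The same holds for groups acting Weyl-transitively, with amenable stabilizers, on any building of finite rank. To this end, we extend Monod's flatmate theorem from Euclidean buildings to buildings of arbitrary type.
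\end{abstract}

\maketitle

\section{Introduction}

There are few families of non-amenable groups whose bounded cohomology is understood in all degrees. Among totally disconnected groups, the main examples act on trees and on Euclidean buildings. Bucher and Monod introduced the complex of aligned chains of a tree, and used it to show that the real continuous bounded cohomology of $\mathrm{SL}_2(\mathbb{Q}_p)$ vanishes in positive degrees \cite{BM19}. In higher rank they proposed to use the \emph{flatmate complex}, formed by the tuples which lie in a common apartment \cite[Conjecture 10]{BM19}. Monod proved that this complex is uniformly acyclic for irreducible Euclidean buildings, and deduced the vanishing for all algebraic groups over non-Archimedean local fields \cite{Mon24}. For trees, Bargagnati and Bogliolo showed that the method only needs an amenable action which is sufficiently transitive on \emph{finite} segments \cite{BB24}.

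In all these cases the Weyl group is amenable. For the other buildings, which include the hyperbolic ones and those of Kac--Moody groups of indefinite type, the vanishing fails. Indeed, Caprace and Fujiwara proved that a Weyl-transitive group of irreducible, non-spherical, non-affine type has an infinite-dimensional space of non-trivial quasimorphisms \cite{CF10}. Their theorem produces many classes, but it does not say what all the classes are, even in degree two. As far as we know, both the determination of the bounded cohomology of these groups and the flatmate problem for their buildings have remained open.

In this article we solve the flatmate problem for every building of finite rank, and we identify the bounded cohomology with that of the Weyl group. Coefficients are always real and trivial. We refer to Section \ref{sec:groups} for the definitions.

\begin{theorem}\label{thm:KM}
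Let $\Lambda$ be a split Kac--Moody group over $\mathbb{F}_q$ with Weyl group $(W,S)$, and let $G$ be its completion. Then:
\begin{itemize}
\item[(1)] $\Hcb^n(G)\cong\Hb^n(W)$ for every $n\geq0$;
\item[(2)] if $q>|S|$, there is an embedding $\Hb^n(W\times W)\to\Hb^n(\Lambda)$ for every $n\geq0$, which is an isomorphism for $n\leq3$.
\end{itemize}
\end{theorem}

In particular, $\Hcb^*(G)$ does not depend on the finite field, and it depends on the Cartan matrix only through $W$. Note that the groups $\Lambda$ are often simple \cite{CR09}, so these classes are not pulled back along a homomorphism to $W$.

To prove Theorem \ref{thm:KM} we carry the idea of \cite{BB24} over to buildings. A finite segment is replaced by the \emph{interval} between two chambers, and we call a tuple \emph{aligned} if it lies in an interval. Transitivity on the intervals of each given shape is exactly Weyl-transitivity. This leads to the following general statement.

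\begin{theorem}\label{thm:general}
Let $G$ be a locally compact second countable group acting Weyl-transitively and with amenable stabilizers on a building of type $(W,S)$, with $S$ finite. Then there is an isomorphism of graded algebras $\Hcb^*(G)\cong\Hb^*(W)$, which is a homeomorphism in each degree.
\end{theorem}

The building need not be locally finite, and the action need not be proper or strongly transitive. What has to be shown is that aligned tuples suffice to compute bounded cohomology.

\begin{theorem}\label{thm:acyclic}
The aligned complex and the flatmate complex of every building of finite rank are uniformly acyclic.
\end{theorem}

We deduce Theorem \ref{thm:acyclic} from a covering property, by a nerve argument modelled on Monod's \cite{Mon24}. The covering property (Proposition \ref{prop:cover}) is the main new point: \emph{every interval is covered by a bounded number of intervals issuing from any prescribed chamber}. A Euclidean apartment is a union of finitely many sectors, but in general there is no such decomposition to rely on. We use instead two combinatorial bounds. The first controls how many times a retraction can fold a minimal gallery. It is due to Chen and Hu, who used it to bound Lusztig's $a$-function \cite{CH25}, and we include a short proof. The second concerns upper bounds in the weak order of $W$, and it allows us to apply the $(p,q)$-theorem of Alon and Kleitman \cite{AK92} in the Tits cone.

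\subsection*{Plan of the paper}
Section \ref{sec:groups} collects what we need on roots, buildings and Kac--Moody groups. Section \ref{sec:bc} explains how complexes of tuples compute bounded cohomology, and Section \ref{sec:aligned} introduces the aligned complex of a building. We prove Theorem \ref{thm:acyclic} in Section \ref{sec:acyclic}, and Theorems \ref{thm:KM} and \ref{thm:general} in Section \ref{sec:proofs}.

\section{Groups acting Weyl-transitively on buildings}\label{sec:groups}

Throughout the paper, $(W,S)$ is a Coxeter system with $S$ finite, $\ell$ is its length function and $d(u,v)=\ell(u^{-1}v)$. Our general references are \cite{AB08,BjB05}.

\subsection{Roots}
Let $V$ be the geometric representation of $W$, with basis $(\alpha_s)_{s\in S}$ and invariant form $\langle\alpha_s,\alpha_t\rangle=-\cos(\pi/m_{st})$. The \emph{roots} are the vectors $w\alpha_s$, and each of them is either positive or negative. The reflection in a root $\alpha$ is $r_\alpha(\eta)=\eta-2\langle\eta,\alpha\rangle\alpha$.

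We also regard a root $\alpha$ as a subset of $W$, namely the half-space
\[\{w\in W: w^{-1}\alpha\text{ is positive}\}.\]
Then $-\alpha=r_\alpha\alpha$ is the complement of $\alpha$, and the negative roots are those which do not contain $1$. If a root $\gamma$ is a non-negative linear combination of two roots $\alpha$ and $\beta$, then $\alpha\cap\beta\subseteq\gamma$. There are exactly $d(u,v)$ roots $\alpha$ containing $v$ but not $u$, and each of them satisfies $d(u,r_\alpha v)<d(u,v)$. Hence the \emph{interval}
\[[u,v]=\{z\in W: d(u,z)+d(z,v)=d(u,v)\}\]
is the intersection of the roots containing $u$ and $v$. In particular,
\begin{equation}\label{eq:weak}
z\in[1,t]\iff t\text{ lies in every negative root containing }z.
\end{equation}

Let $C=\{\xi\in V^*:\xi(\alpha_s)\geq0\text{ for all }s\}$, and define $\rho\in C$ by $\rho(\alpha_s)=1$. The \emph{Tits cone} $U=\bigcup_{w\in W}wC$ is convex, and
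\begin{equation}\label{eq:tits}
w\in\alpha\iff(w\rho)(\alpha)>0\iff\xi(\alpha)>0\text{ for some }\xi\in wC.
\end{equation}

\begin{defn}
Two roots $\alpha,\beta$ are \emph{nested} if one contains the other. They \emph{cross} if the four sets $(\pm\alpha)\cap(\pm\beta)$ are non-empty. A sequence $z_0,\dots,z_m$ in $W$ is \emph{monotone} if, for every root $\alpha$, the set $\{i:z_i\in\alpha\}$ is an initial or a final segment of $\{0,\dots,m\}$, possibly empty.
\end{defn}

Minimal galleries are monotone. We will often use the following observation: if some element of $W$ lies in both $\alpha$ and $\beta$, and some element lies in neither, then $\alpha$ and $\beta$ are nested or cross.

\begin{lemma}\label{lem:roots}
\leavevmode
\begin{itemize}
\item[(a)] Two roots $\alpha,\beta$ are nested if and only if $\langle\alpha,\beta\rangle\geq1$. They cross if and only if $|\langle\alpha,\beta\rangle|<1$.
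\item[(b)] The set $\mathcal{K}=\{\langle\alpha,\beta\rangle:\alpha\text{ and }\beta\text{ cross}\}$ is finite.
\item[(c)] There is $D=D(W,S)$ such that every set of pairwise crossing roots has at most $D$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
Items (a) and (b) are results of Brink and Howlett \cite{BH93}; see also \cite[Section 4.7 and Proposition 4.5.5]{BjB05}. Item (c) is due to Niblo and Reeves \cite{NR03}. It also follows from (b). Indeed, the polynomial $\prod_{t\in\mathcal K}(\langle\alpha,\cdot\rangle-t)$ vanishes at the roots crossing $\alpha$, but not at $\alpha$. So pairwise crossing roots give linearly independent polynomials of degree at most $|\mathcal K|$ on $V$.
\end{proof}

\subsection{Buildings}
A \emph{building} of type $(W,S)$ is a non-empty set $X$ of \emph{chambers} with a map $\delta\colon X\times X\to W$ satisfying the following conditions, where $w=\delta(x,y)$ and $s\in S$:
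\begin{itemize}
\item $w=1$ if and only if $x=y$;
\item if $\delta(y,z)=s$ then $\delta(x,z)\in\{w,ws\}$, and $\delta(x,z)=ws$ when $\ell(ws)>\ell(w)$;
\item there is $z$ with $\delta(y,z)=s$ and $\delta(x,z)=ws$.
\end{itemize}
The group $W$ is itself a building, with $\delta(u,v)=u^{-1}v$. Intervals in $X$ are defined as in $W$, using the metric $\ell\circ\delta$. An \emph{isometry} is a map preserving $\delta$. A \emph{chart} is an isometry $\iota\colon W\to X$, and its image is an \emph{apartment}.

A \emph{spherical residue} of type $J\subseteq S$ is a set $\{y:\delta(x,y)\in\langle J\rangle\}$, where $\langle J\rangle$ is finite. Single chambers are spherical residues. For $Y\subseteq X$, we denote by $\Sph(Y)$ the set of spherical residues which meet $Y$, ordered by inclusion. A chart $\iota$ induces an isomorphism $\Sph(W)\to\Sph(\iota W)$, again denoted by $\iota$. We need three standard facts.
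\begin{itemize}
\item[(B1)] Every isometry from a subset of $W$ to $X$ extends to a chart \cite[Theorem 5.73]{AB08}.
\item[(B2)] A chart $\iota$ maps $[u,v]$ onto $[\iota u,\iota v]$. Two charts which agree at $u$ and $v$ agree on $[u,v]$ \cite[Chapter 5]{AB08}.
\item[(B3)] For any two charts $\iota,\iota'$ there is $w\in W$ such that, for all $R,R'\in\Sph(W)$, the equality $\iota R=\iota'R'$ implies $R'=wR$ \cite[Proposition 4.101]{AB08}.
\end{itemize}

The geometric realization $|\Sph(X)|$ carries a CAT(0) metric in which each $|\Sph(\iota W)|$ is a convex copy of the Davis complex $|\Sph(W)|$ \cite{Dav98}.

\begin{lemma}\label{lem:convex}
If $Y$ is an interval or an apartment, then $|\Sph(Y)|$ is convex in $|\Sph(X)|$.
\end{lemma}

\begin{proof}
By (B1) and (B2) it remains to treat $Y=[u,v]$ in $X=W$. For a root $\alpha$, the complexes $|\Sph(\alpha)|$ and $|\Sph(-\alpha)|$ cover $|\Sph(W)|$ and meet in the fixed set of $r_\alpha$. This set is convex, so both complexes are convex. It now suffices to check that $\Sph([u,v])$ is the intersection of the $\Sph(\alpha)$ with $u,v\in\alpha$. Let $R$ be a residue meeting all these roots, and let $z$ be the projection of $u$ to $R$. Then $z\in[u,z']$ for every $z'\in R$. Hence $z$ lies in all these roots, that is, $z\in[u,v]$. The other inclusion is clear.
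\end{proof}

\begin{defn}
Let $G$ be a locally compact group acting on $X$ by isometries, with open chamber stabilizers. The action is \emph{Weyl-transitive} if $G$ is transitive on $\{(x,y):\delta(x,y)=w\}$ for every $w\in W$. It has \emph{amenable stabilizers} if the stabilizer of every spherical residue is amenable.
\end{defn}

\subsection{Kac--Moody groups}\label{sec:KM}
Let $\Lambda$ be a split Kac--Moody group over $\mathbb{F}_q$ in the sense of Tits \cite{Tit87}. It acts on two locally finite buildings $X_+$ and $X_-$ of type $(W,S)$, and both actions are Weyl-transitive by the Bruhat decomposition. Let $G_\pm$ be the closure of the image of $\Lambda$ in $\Aut(X_\pm)$. We call $G=G_+$ the \emph{completion} of $\Lambda$. The groups $G_\pm$ are locally compact and second countable, and the stabilizers of spherical residues are compact and open. The map $\Lambda\to G_+\times G_-$ has finite kernel, and for $q>|S|$ its image is a lattice \cite{Rem99,CR09}.

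\section{Bounded cohomology and complexes of tuples}\label{sec:bc}

For a locally compact group $G$, the space $\Hcb^n(G)$ is the $n$-th cohomology of the complex of $G$-invariant continuous bounded functions $G^{\bullet+1}\to\R$, with the homogeneous differential. The supremum norm induces a seminorm on it, and the usual cup product makes $\Hcb^*(G)$ a graded algebra. For discrete groups we write $\Hb^*$.

A \emph{complex of tuples} on a set $E$ is a sequence of subsets $T_n\subseteq E^{n+1}$, $n\geq0$, which is closed under deleting coordinates. Its chain complex is
\[0\leftarrow\R\leftarrow\R[T_0]\leftarrow\R[T_1]\leftarrow\cdots,\]
where the boundary $\partial$ is the alternating sum of the faces and $\R$, in degree $-1$, is spanned by the empty tuple. We use the $\ell^1$-norms. For $e\in E$ we set $e*(e_0,\dots,e_n)=(e,e_0,\dots,e_n)$, so that $\partial(e*z)=z-e*\partial z$.

\begin{defn}
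A complex of tuples is \emph{uniformly acyclic} if there is a linear map $h$ of degree $1$ on its chain complex, bounded in each degree, with $\partial h+h\partial=\id$.
\end{defn}

\begin{prop}\label{prop:compute}
Let $G$ be a locally compact second countable group acting on a countable set $E$ with open amenable stabilizers. Let $T_\bullet$ be a $G$-invariant, uniformly acyclic complex of tuples on $E$. Then the cohomology of $\ell^\infty(T_\bullet)^G$ is isomorphic to $\Hcb^*(G)$ as a graded algebra, by a homeomorphism in each degree.
\end{prop}

\begin{proof}
Each $T_n$ is countable with open amenable stabilizers, so it is an amenable regular $G$-space. Hence $\ell^\infty(T_n)$ is relatively injective \cite[Theorem 5.7.1]{Mon01}.

The identity component $G^0$ acts trivially on $E$. Let $K$ be a compact open subgroup of $G/G^0$, with normalized Haar measure, and replace $h$ by $\sigma\mapsto\int_Kk\,h(k^{-1}\sigma)\,dk$. The integrand is locally constant, and the new map is a bounded $K$-equivariant contracting homotopy. Its dual therefore preserves the continuous vectors, so $\ell^\infty(T_\bullet)$ is a strong resolution of $\R$. The same applies to the complex of all tuples, for which we start from $h(\sigma)=e*\sigma$ with $e\in E$ fixed.

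Strong resolutions by relatively injective modules compute $\Hcb^*(G)$, and $G$-morphisms between them which extend $\id_\R$ induce topological isomorphisms \cite[Section 7.2]{Mon01}. We apply this to the maps
\[C_{\mathrm b}(G^{\bullet+1})\longleftarrow\ell^\infty(E^{\bullet+1})\longrightarrow\ell^\infty(T_\bullet)\]
given by an orbit map and by restriction. Both preserve cup products.
\end{proof}

\section{The aligned complex of a building}\label{sec:aligned}

\begin{defn}
A tuple of spherical residues of a building $X$ is \emph{aligned} if all its entries lie in $\Sph(Y)$ for a single interval $Y$. The aligned tuples form the \emph{aligned complex} $\mathcal A_\bullet(X)$. Using apartments in place of intervals, we obtain the \emph{flatmate complex}.
\end{defn}

For a tree, the spherical residues correspond to vertices and edges, and we recover the aligned tuples of \cite{BM19} in the barycentric subdivision. Likewise, in irreducible Euclidean type our flatmate complex is that of \cite{Mon24}, with the barycenters of all simplices allowed as entries.

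We will fill cycles using the following lemma, a simple case of the uniform nerve principle of Monod \cite[Section 2]{Mon24}.

\begin{lemma}\label{lem:nerve}
For all $m\geq1$ and $n\geq-1$ there is a constant $L(m,n)$ with the following property. Let $E_1,\dots,E_m$ be sets whose nerve is contractible, and consider the complex of the tuples contained in some $E_j$. Then every $n$-cycle $z$ of this complex bounds a chain of norm at most $L(m,n)\|z\|$.
\end{lemma}

\begin{proof}
Call two points of $\bigcup_jE_j$ equivalent if they lie in the same sets $E_j$, and let $\pi$ send each point to a chosen representative of its class. The prism operator
\[(e_0,\dots,e_n)\longmapsto\sum_{i=0}^n(-1)^i(e_0,\dots,e_i,\pi e_i,\dots,\pi e_n)\]
preserves the complex, so $z-\pi z$ bounds a chain of norm at most $(n+1)\|z\|$. The cycle $\pi z$ lies in the ordered chain complex of the union of the full simplices on the sets $\pi E_j$. These sets have the same nerve as the $E_j$, so this union is contractible. It has at most $2^m$ vertices. Thus only finitely many simplicial complexes occur, and in each of them $n$-cycles can be filled with a linear bound, by finite dimensionality.
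\end{proof}

\section{Proof of Theorem \ref{thm:acyclic}}\label{sec:acyclic}

Most of this section is spent on the following covering property.

\begin{prop}\label{prop:cover}
There is $N=N(W,S)$ such that, for every building $X$ of type $(W,S)$ and every chamber $c\in X$:
\begin{itemize}
\item[(a)] every apartment is covered by at most $N$ apartments containing $c$;
\item[(b)] every interval is covered by at most $N$ intervals of the form $[c,z]$.
\end{itemize}
\end{prop}

We first prove (a), then (b) for $X=W$, and finally we combine the two.

\subsection{Covering an apartment}\label{sec:folds}
Fix a chart $\iota$ and a chamber $c$, and define $\kappa\colon W\to W$ by
\[\delta(c,\iota w)=\kappa(w)^{-1}w.\]
We think of $\kappa(w)$ as the position which $c$ appears to have in the apartment, when seen from $\iota w$.

Let $w'=ws$ with $s\in S$, and let $\alpha$ be the root containing $w'$ but not $w$. If $\delta(c,\iota w')=\delta(c,\iota w)s$, then $\kappa(w')=\kappa(w)$. Otherwise the axioms give $\delta(c,\iota w')=\delta(c,\iota w)$ and $d(\kappa(w),w')<d(\kappa(w),w)$, which means that
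\begin{equation}\label{eq:fold}
\kappa(w')=r_\alpha\kappa(w)\qquad\text{and}\qquad\kappa(w)\in\alpha.
\end{equation}
In this case we call $(w,w')$ a \emph{fold}, with root $\alpha$.

The next lemma is a reformulation of \cite[Theorems 1.4 and 1.5]{CH25}. As in that paper, the proof enlarges a family of crossing roots at each fold, after reflecting a part of it.

\begin{lemma}[Chen--Hu]\label{lem:folds}
A minimal gallery in $W$ contains at most $D$ folds.
\end{lemma}

\begin{proof}
Let $y$ be the last term of the gallery. For a term $w$, let $I(w)$ be the set of roots which contain $\kappa(w)$ and $y$, but not $w$. Let $\omega(w)\leq D$ be the largest size of a pairwise crossing subset of $I(w)$.

Let $w,w'$ be consecutive terms. By monotonicity, no root of $I(w')$ contains $w$. So if $(w,w')$ is not a fold, then $I(w')\subseteq I(w)$ and $\omega(w)\geq\omega(w')$. The lemma is therefore a consequence of the following claim.

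\begin{claim}
If $(w,w')$ is a fold, then $\omega(w)\geq\omega(w')+1$.
\end{claim}

Let $\alpha$ be the root of the fold, $r=r_\alpha$ and $k=\kappa(w)$. Then $rw=w'$, and $k,y\in\alpha$, so $\alpha\in I(w)$. Every $\gamma\in I(w')$ satisfies
\[y\in\gamma,\qquad k\in r\gamma,\qquad w,w'\notin\gamma\cup r\gamma.\]
The elements $y$, $rk$, $w'$, $w$ lie in the four different sets $(\pm\gamma)\cap(\pm\alpha)$. Hence $\gamma$ crosses $\alpha$, and so does $r\gamma$.

Let $\Omega\subseteq I(w')$ be pairwise crossing, and set
\[\Omega_+=\{\gamma:\gamma\in\Omega,\ \langle\gamma,\alpha\rangle\geq0\},\qquad
\Omega_-=\{r\gamma:\gamma\in\Omega,\ \langle\gamma,\alpha\rangle<0\}.\]
Each of these two families is pairwise crossing. For $\beta\in\Omega_+\cup\Omega_-$ we have $\beta=r\beta+2\langle\beta,\alpha\rangle\alpha$ with $\langle\beta,\alpha\rangle\geq0$, so $r\beta\cap\alpha\subseteq\beta$. Each of $y$ and $k$ lies in $\alpha$ and in one of $\beta$, $r\beta$. Therefore both lie in $\beta$, and $\beta\in I(w)$.

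Let $\Omega_1$ be the set of members of $\Omega_+\cup\Omega_-$ which are minimal for inclusion. Let $\Omega_2$ be the set of members of $\Omega_+\cup\Omega_-$ which contain both a member of $\Omega_+$ and a member of $\Omega_-$, equality being allowed. Since $\Omega_+$ and $\Omega_-$ are antichains for inclusion, so are $\Omega_1$ and $\Omega_2$, and
\[\Omega_1\cup\Omega_2=\Omega_+\cup\Omega_-,\qquad\Omega_1\cap\Omega_2=\Omega_+\cap\Omega_-.\]
In particular $|\Omega_1|+|\Omega_2|=|\Omega|$. If $\beta\in\Omega_2$ contains $\beta_+\in\Omega_+$ and $\beta_-\in\Omega_-$, then $k\in r\beta_+\subseteq r\beta$ and $y\in r\beta_-\subseteq r\beta$. Thus
\[\Omega'=\{\alpha\}\cup\Omega_1\cup r\Omega_2\subseteq I(w).\]

We check that $\langle\beta,r\beta'\rangle<1$ for $\beta\in\Omega_1$ and $\beta'\in\Omega_2$. If one of $\beta,\beta'$ lies in $\Omega_+$ and the other in $\Omega_-$, this number is the product of two distinct members of $\Omega$, so it is less than $1$. Otherwise $\beta$ and $\beta'$ are distinct members of the same family $\Omega_\pm$, and
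\[\langle\beta,r\beta'\rangle=\langle\beta,\beta'\rangle-2\langle\beta,\alpha\rangle\langle\beta',\alpha\rangle\leq\langle\beta,\beta'\rangle<1.\]
By Lemma \ref{lem:roots}(a), the set $\Omega'$ consists of $|\Omega|+1$ roots, no two of which are nested. They all contain $y$ and omit $w$, so they cross pairwise. This proves the claim.
\end{proof}

\begin{lemma}\label{lem:apartment}
The map $\kappa$ takes at most $N_1=(D+1)^D$ values. For each value $k$ there is a chart $\iota_k$ which sends $k$ to $c$ and agrees with $\iota$ on $Y_k=\kappa^{-1}(k)$.
\end{lemma}

\begin{proof}
By the definition of $\kappa$, the map on $Y_k\cup\{k\}$ which equals $\iota$ on $Y_k$ and sends $k$ to $c$ is a well-defined isometry. By (B1) it extends to a chart $\iota_k$. Conversely, if $\iota_kw=\iota w$ then $\delta(c,\iota w)=k^{-1}w$, so $w\in Y_k$. Thus $Y_k$ is the set where two charts agree, and by (B2) it contains the interval between any two of its elements.

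Let $(w,w')$ be a fold with $w\in Y_k$, and let $\alpha$ be its root. Then $k\in\alpha$ by \eqref{eq:fold}. Moreover $\alpha\cap Y_k=\emptyset$, since an element $z$ of this intersection would give $w'\in[w,z]\subseteq Y_k$. Let $\beta$ be the root of another fold starting in $Y_k$. If $\alpha\subseteq\beta$, then $\beta$ contains $w'$ but not $w$, so $\beta=\alpha$. Hence distinct roots of folds starting in $Y_k$ are never nested. They all contain $k$ and omit $Y_k$, so they cross pairwise, and there are at most $D$ of them.

By \eqref{eq:fold}, a fold can therefore change a given value of $\kappa$ in at most $D$ ways. By Lemma \ref{lem:folds}, every value is reached from $\kappa(1)$ after at most $D$ such changes.
\end{proof}

\subsection{Covering an interval of $W$}
By \eqref{eq:weak}, we need to understand when a family of negative roots has a common element. We show that this depends only on the Gram matrix. The proof starts by separating the family from the Tits cone, as in the study of joins in the weak order by Hohlweg and Labb\'e \cite{HL16}.

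\begin{lemma}\label{lem:gram}
Let $\theta_1,\dots,\theta_n$ and $\theta'_1,\dots,\theta'_n$ be negative roots with $\langle\theta_i,\theta_j\rangle=\langle\theta'_i,\theta'_j\rangle$ for all $i,j$. If $\bigcap_i\theta_i=\emptyset$, then $\bigcap_i\theta'_i=\emptyset$.
\end{lemma}

\begin{proof}
Let $Z=\{\eta\in V:\xi(\eta)\leq0\text{ for all }\xi\in U\}$. This is a $W$-invariant convex cone, and it contains no root. By \eqref{eq:tits}, the convex cone $\{(\xi(\theta_i))_i:\xi\in U\}\subseteq\R^n$ misses the open positive orthant. A separating hyperplane gives $a\in\R^n_{\geq0}\setminus\{0\}$ with $\sum_ia_i\theta_i\in Z$. We choose such an $a$ with minimal support $J$; note that $|J|\geq2$. By minimality, all the elements of
\[Z_J=\Big\{b\in\R_{\geq0}^J\setminus\{0\}:\sum_{i\in J}b_i\theta_i\in Z\Big\}\]
have strictly positive coordinates.

For $j\in J$, let $\tau_j$ be the linear map of $\R^J$ which subtracts $2\sum_ib_i\langle\theta_i,\theta_j\rangle$ from $b_j$ and fixes the other coordinates. It describes the action of $r_{\theta_j}$ on the vectors $\sum_ib_i\theta_i$. By hypothesis it also describes the action of $r_{\theta'_j}$ on the vectors $\sum_ib_i\theta'_i$.

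We have $\tau_jZ_J\subseteq Z_J$. Indeed, for $b\in Z_J$ the whole segment from $b$ to $\tau_jb$ is mapped into $Z$, and only the $j$-th coordinate varies along it. By the minimality of $J$, this coordinate cannot reach $0$.

Let $W'$ be generated by the $r_{\theta'_j}$, $j\in J$, and let $\eta'=\sum_ja_j\theta'_j$. We have shown that every vector of the orbit $W'\eta'$ is a combination of the $\theta'_j$, $j\in J$, with positive coefficients. Suppose that some $w$ lies in all the $\theta'_j$. Then
\[(uw\rho)(\eta')=(w\rho)(u^{-1}\eta')>0\qquad\text{for every }u\in W'.\]
Now choose $u\in W'$ minimizing $\ell(uw)$. Then $uw\notin\theta'_j$ for all $j\in J$, since otherwise $r_{\theta'_j}uw$ would be shorter. Hence $(uw\rho)(\eta')<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ladder}
There is $m=m(W,S)$ such that every monotone sequence $z_0,\dots,z_m$ has two consecutive terms which lie in a common interval $[1,t]$.
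\end{lemma}

\begin{proof}
Suppose that $z_0,\dots,z_m$ is monotone and has no such pair. We derive a contradiction for $m$ large.

A negative root containing some $z_i$ contains $z_0$ or $z_m$. We call it \emph{initial} if it contains only $z_0$ among these two, \emph{final} if it contains only $z_m$, and \emph{constant} if it contains both. Constant roots contain every $z_i$. There are finitely many of them, and those which are minimal for inclusion cross pairwise. So there are at most $D$ minimal constant roots.

Fix $1\leq i\leq m$. By \eqref{eq:weak}, the finitely many negative roots containing $z_{i-1}$ or $z_i$ have empty intersection. We discard the non-minimal constant roots, which does not change the intersection, and then pass to a minimal subfamily with empty intersection. We write this subfamily as $A_i\sqcup B_i\sqcup C_i$, where $A_i$, $B_i$, $C_i$ consist of initial, final and constant roots respectively. No two of its members are nested. The members of $A_i\cup C_i$ contain $z_0$ and omit $1$, so they cross pairwise. The same holds for $B_i\cup C_i$, using $z_m$. In particular $|A_i|,|B_i|\leq D$.

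By monotonicity,
\begin{equation}\label{eq:ladder}
\text{for }i<j,\text{ every member of }A_j\cup B_i\text{ contains }z_i.
\end{equation}
So for $i<j$ every member of $B_i$ crosses every member of $A_j$, as the four elements $z_i,z_0,z_m,1$ show. Let us order the roots of $W$ once and for all, and let $M_{ij}$ be the matrix $(\langle\beta,\alpha\rangle)_{\beta\in B_i,\,\alpha\in A_j}$. By Lemma \ref{lem:roots}, the number of possibilities for each of the following data is bounded in terms of $(W,S)$:
\begin{itemize}
\item the set $C_i$, and the Gram matrices of the lists $(A_i,C_i)$ and $(B_i,C_i)$;
\item the matrix $M_{ij}$, for $i<j$.
\end{itemize}
If $m$ is large, Ramsey's theorem gives a set $F$ of $D^2(|S|+1)+2$ indices on which the first data are constant, and such that $M_{ij}$ is equal to a fixed matrix $M$ for all $i<j$ in $F$.

Let $i<j$ be in $F$. The family $(A_i,B_i,C_i)$ has empty intersection, while by \eqref{eq:ladder} all the members of $(A_j,B_i,C_i)$ contain $z_i$. By Lemma \ref{lem:gram} the two Gram matrices differ, and this can only mean that $M_{ii}\neq M$. This applies to every $i\in F$ except the largest.

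Since $M$ has at most $D^2$ entries, there are a subset $F'\subseteq F$ with $|S|+2$ elements and one position in which $M_{ii}$ differs from $M$ for all $i\in F'$. Let $\mu$ be the entry of $M$ in this position, and let $\beta_i\in B_i$ and $\gamma_i\in A_i$ label its row and its column. The matrix
\[\big(\langle\beta_i,\gamma_j\rangle-\mu\big)_{i,j\in F'}\]
is triangular with non-zero diagonal entries, so it has rank $|S|+2$. But its rank is at most $\dim V+1=|S|+1$.
\end{proof}

To pass from pairs of elements to a whole interval, we use the following theorem.

\begin{thm}[{\cite{AK92}}]\label{thm:AK}
For all $p\geq n+1$ there is a constant $P(p,n)$ with the following property. Consider a finite family of non-empty convex subsets of $\R^n$ such that, among any $p$ members, some $n+1$ have a common point. Then there is a set of at most $P(p,n)$ points which meets every member.
\end{thm}

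Compactness of the sets is not needed here: one can pick a point in each non-empty intersection of members, and replace each member by the convex hull of the chosen points which it contains.

\begin{lemma}\label{lem:thin}
There is $N_2=N_2(W,S)$ such that, for all $k,u,v\in W$, the interval $[u,v]$ is covered by at most $N_2$ intervals of the form $[k,t]$.
\end{lemma}

\begin{proof}
We may assume that $k=1$. Let $n=|S|$. For $z$ in the finite set $[u,v]$, consider the convex subset of $V^*\cong\R^n$ given by
\[U_z=\{\xi\in U:\xi(\theta)>0\text{ for every negative root }\theta\ni z\}.\]
By \eqref{eq:weak} and \eqref{eq:tits},
\begin{equation}\label{eq:shadow}
z\in[1,t]\iff t\rho\in U_z\iff tC\cap U_z\neq\emptyset.
\end{equation}

Any two roots containing $v$ but not $u$ are nested or cross. By Dilworth's theorem, these roots can be partitioned into $D$ chains, some possibly empty. Let $\nu_a(z)$ be the number of roots of the $a$-th chain which contain $z$. A root which does not separate $u$ from $v$ either contains $[u,v]$ or misses it. Hence a sequence in $[u,v]$ is monotone as soon as each of $\nu_1,\dots,\nu_D$ is weakly increasing or weakly decreasing along it.

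Let $m$ be as in Lemma \ref{lem:ladder}. Applying the Erd\H{o}s--Szekeres theorem $D$ times, we find $p=p(W,S)$ such that any $p$ elements of $[u,v]$ include $m(n+1)+1$ distinct elements which form a monotone sequence $z_0,\dots,z_{m(n+1)}$. We apply Lemma \ref{lem:ladder} to the terms whose index is a multiple of $n+1$, and obtain $i$ and $t$ with $z_i,z_{i+n+1}\in[1,t]$. By monotonicity, every root containing these two terms contains the terms between them. So $z_i,\dots,z_{i+n+1}$ all lie in $[1,t]$, and the corresponding sets $U_z$ all contain $t\rho$.

By Theorem \ref{thm:AK}, there are at most $N_2=P(p,n)$ points $\xi_j\in U$ such that every $U_z$ contains one of them. Choose $t_j$ with $\xi_j\in t_jC$. By \eqref{eq:shadow}, the intervals $[1,t_j]$ cover $[u,v]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
We take $N=N_1N_2$. By Lemma \ref{lem:apartment}, an apartment $\iota W$ is covered by the apartments $\iota_kW$, which contain $c$. This proves (a).

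By (B1) and (B2), every interval of $X$ has the form $\iota[u,v]$. For each value $k$ of $\kappa$, Lemma \ref{lem:thin} covers $[u,v]$ by at most $N_2$ intervals $[k,t_{kj}]$. Then
\[\iota[u,v]=\bigcup_k\iota_k\big(Y_k\cap[u,v]\big)\subseteq\bigcup_{k,j}\iota_k[k,t_{kj}]=\bigcup_{k,j}[c,\iota_kt_{kj}],\]
which proves (b).
\end{proof}

\subsection{The contracting homotopy}
We can now cut each tuple into boundedly many pieces which can be coned off to a fixed chamber.

\begin{restated}{thm:acyclic}
The aligned complex and the flatmate complex of every building of finite rank are uniformly acyclic.
\end{restated}

\begin{proof}
We treat both complexes at once. By a \emph{block} we mean an interval in the first case and an apartment in the second. A block $Y$ \emph{carries} a tuple if all the entries lie in $\Sph(Y)$. Fix a chamber $c$.

For a non-empty tuple $\sigma$ of the complex, let $E(\sigma)$ be the intersection of the sets $\Sph(Y)$ over all the blocks $Y$ carrying $\sigma$. Using Proposition \ref{prop:cover}, choose at most $N$ blocks containing $c$ which cover some block carrying $\sigma$. Let $\mathcal J(\sigma)$ consist of the blocks chosen for $\sigma$ and for all its non-empty subtuples. If $\sigma$ has degree $n$, then $|\mathcal J(\sigma)|\leq2^{n+1}N$. Let $T(\sigma)$ be the complex of the tuples contained in one of the sets
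\[E(\sigma)\cap\Sph(Y),\qquad Y\in\mathcal J(\sigma).\]
If $\tau$ is a face of $\sigma$, then $E(\tau)\subseteq E(\sigma)$ and $T(\tau)\subseteq T(\sigma)$.

\begin{claim}
The nerve of the sets $E(\sigma)\cap\Sph(Y)$, $Y\in\mathcal J(\sigma)$, is contractible.
\end{claim}

\begin{proof}[Proof of the claim]
The smallest residue of a chain in $E(\sigma)$ meets every block carrying $\sigma$, so it meets some $Y\in\mathcal J(\sigma)$. The whole chain then lies in $\Sph(Y)$. Thus the subcomplexes $|E(\sigma)\cap\Sph(Y)|$ cover $|E(\sigma)|$. By Lemma \ref{lem:convex}, the complex $|E(\sigma)|$ and all the non-empty intersections of these subcomplexes are convex, hence contractible. The claim follows from the nerve theorem.
\end{proof}

We define a chain map $\varphi$ by induction on the degree, starting with the identity in degree $-1$. For $\sigma$ of degree $n$, the chain $\varphi(\partial\sigma)$ is a cycle of $T(\sigma)$. By Lemma \ref{lem:nerve} we can choose a chain $\varphi(\sigma)$ of $T(\sigma)$ with
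\[\partial\varphi(\sigma)=\varphi(\partial\sigma),\qquad\|\varphi(\sigma)\|\leq L(2^{n+1}N,n-1)\,\|\varphi(\partial\sigma)\|.\]
So $\varphi$ is bounded in each degree.

Next, we set $\psi=0$ in degree $-1$ and, for $\sigma=(R_0,\dots,R_n)$,
\[\psi(\sigma)=R_0*\big(\sigma-\varphi(\sigma)-\psi(\partial\sigma)\big).\]
By induction, all the tuples appearing in $\psi(\sigma)$ are contained in $E(\sigma)$, so they belong to our complex. Also by induction, the chain in parentheses is a cycle, $\partial\psi+\psi\partial=\id-\varphi$, and $\psi$ is bounded in each degree.

Finally, every tuple appearing in $\varphi(\sigma)$ is carried by a block containing $c$. Hence
\[h(\sigma)=\psi(\sigma)+\{c\}*\varphi(\sigma)\]
is a chain of our complex. The map $h$ is bounded in each degree, and $\partial h+h\partial=(\id-\varphi)+\varphi=\id$.
\end{proof}

\begin{rem}
The bounds on $h$ depend only on $(W,S)$ and on the degree. The statement on aligned tuples is not trivial even for $X=W$, and we will use it in this case too.
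\end{rem}

\section{Proof of Theorem \ref{thm:KM} and Theorem \ref{thm:general}}\label{sec:proofs}

We begin with the general statement, from which the one on Kac--Moody groups will follow.

\begin{restated}{thm:general}
Let $G$ be a locally compact second countable group acting Weyl-transitively and with amenable stabilizers on a building of type $(W,S)$, with $S$ finite. Then there is an isomorphism of graded algebras $\Hcb^*(G)\cong\Hb^*(W)$, which is a homeomorphism in each degree.
\end{restated}

\begin{proof}
Let $X$ be the building. The group $G$ is transitive on the chambers, with open stabilizers, so $X$ and $\Sph(X)$ are countable. By Theorem \ref{thm:acyclic} and Proposition \ref{prop:compute}, the complex $\ell^\infty(\mathcal A_\bullet(X))^G$ computes $\Hcb^*(G)$. The group $W$ acts on $\Sph(W)$ with finite stabilizers, so in the same way $\ell^\infty(\mathcal A_\bullet(W))^W$ computes $\Hb^*(W)$.

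Fix a chart $\iota$. By (B2) it maps aligned tuples to aligned tuples, and the pull-back $\iota^*$ commutes with differentials and cup products. We are left with the following claim, which plays the role of the restriction to a line in \cite{BM19,BB24}.

\begin{claim}
For every $n\geq0$, the pull-back is an isometric isomorphism
\[\iota^*\colon\ell^\infty(\mathcal A_n(X))^G\longrightarrow\ell^\infty(\mathcal A_n(W))^W.\]
\end{claim}

Let $\sigma\in\mathcal A_n(W)$ have its entries in $\Sph([u,v])$, and let $\iota'$ be another chart. By Weyl-transitivity there is $g\in G$ such that the charts $g\iota$ and $\iota'$ agree at $u$ and $v$. By (B2) they agree on $[u,v]$. A residue is determined by its type and by one of its chambers, so $g\iota\sigma=\iota'\sigma$.

It follows that, for a $G$-invariant $f$, the function $\iota^*f$ does not depend on the chart. It is $W$-invariant, because $u\mapsto\iota(wu)$ is a chart for every $w\in W$. By (B1) and (B2), every aligned tuple of $X$ has the form $\iota'\sigma$ for some chart $\iota'$ and some $\sigma\in\mathcal A_n(W)$. Hence $\iota^*$ preserves the supremum norm.

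For the surjectivity, take $f\in\ell^\infty(\mathcal A_n(W))^W$ and set $\tilde f(\iota'\sigma)=f(\sigma)$. If $\iota'\sigma=\iota''\sigma'$, then $\sigma'\in W\sigma$ by (B3), so $\tilde f$ is well defined. It is $G$-invariant, since $g\iota'$ is a chart for every $g\in G$, and $\iota^*\tilde f=f$. This proves the claim and the theorem.
\end{proof}

\begin{rem}
Transitivity is not needed for the first step of the proof. Aligned cochains compute the bounded cohomology of every locally compact second countable group acting with amenable stabilizers on a countable building of finite rank. This applies, for instance, to Coxeter groups and to lattices of locally finite buildings.
\end{rem}

We now specialize to Kac--Moody groups.

\begin{restated}{thm:KM}
Let $\Lambda$ be a split Kac--Moody group over $\mathbb{F}_q$ with Weyl group $(W,S)$, and let $G$ be its completion. Then:
\begin{itemize}
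\item[(1)] $\Hcb^n(G)\cong\Hb^n(W)$ for every $n\geq0$;
\item[(2)] if $q>|S|$, there is an embedding $\Hb^n(W\times W)\to\Hb^n(\Lambda)$ for every $n\geq0$, which is an isomorphism for $n\leq3$.
\end{itemize}
\end{restated}

\begin{proof}[Proof of Theorem \ref{thm:KM}, item (1)]
As recalled in Section \ref{sec:KM}, the group $G$ acts Weyl-transitively on $X_+$, and the stabilizers of spherical residues are compact and open. So Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KM}, item (2)]
The product $X_+\times X_-$ is a building with Weyl group $W\times W$. The group $G_+\times G_-$ acts on it Weyl-transitively, with compact open stabilizers. By Theorem \ref{thm:general},
\[\Hcb^*(G_+\times G_-)\cong\Hb^*(W\times W).\]
Let $\Gamma$ be the image of $\Lambda$ in $G_+\times G_-$. Since the kernel is finite, $\Hb^*(\Gamma)\cong\Hb^*(\Lambda)$. The group $\Gamma$ is a lattice, and both its projections are dense by the definition of $G_\pm$.

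For a lattice with dense projections in a product of two locally compact second countable groups, the restriction map in real bounded cohomology is injective in all degrees \cite[Proposition 8.6.2]{Mon01}. By a theorem of Monod it is bijective in degrees less than $4$; this is \cite[Theorem 1.9]{Mon10}, applied to the functions of mean zero in the induction module $L^\infty((G_+\times G_-)/\Gamma)$. The statement follows.
\end{proof}

\begin{rem}
Since the isomorphism of Theorem \ref{thm:general} is a homeomorphism, properties of the seminorm also pass from $W$ to $G$. Suppose that $W$ has an irreducible factor which is neither finite nor affine. This factor is a retract of $W$, and it is acylindrically hyperbolic \cite{CF10,Sis18}. By \cite{FFPS19}, the classes of seminorm zero then form an infinite-dimensional subspace of $\Hb^3(W)$. Hence $\Hcb^3(G)$ is not Hausdorff, for every $G$ as in Theorem \ref{thm:general}.
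\end{rem}

\end{document}
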